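\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs,mathtools}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=red, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Removable singularities for area-minimizing currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
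We show that closed sets of $(p-1)$-dimensional Hausdorff measure zero are removable for $p$-dimensional area-minimizing cycles, in every codimension and in every Riemannian manifold. Finiteness of the area near the set is part of the conclusion. As a consequence, the Remmert--Stein--Shiffman extension theorem holds in every calibrated geometry.
\end{abstract}

\maketitle

\section{Introduction}

A minimal graph over a domain in $\R^p$ extends across any closed set of $(p-1)$-dimensional Hausdorff measure zero, with no hypothesis on its behavior near that set. This is due to Bers~\cite{Ber51} for a point, to Nitsche~\cite{Nit65} and De~Giorgi--Stampacchia~\cite{DGS65} for compact sets, and to Miranda~\cite{Mir77} and Simon~\cite{Sim77} in general. Recently, Kim~\cite{Kim25} found the same phenomenon for nonlocal minimal graphs and compact sets of $(s,1)$-capacity zero. In these theorems the main difficulty is to show that the energy is finite near the singular set, and the proofs depend on the unknown being a scalar function.

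In higher codimension, a theorem of equal strength is known for complex varieties. Extending the work of Remmert--Stein~\cite{RS53}, Shiffman~\cite{Shi68} proved that a complex variety of real dimension $p$ extends across any closed set $E$ with $\Hm^{p-1}(E)=0$, and Harvey~\cite{Har74} did the same for closed positive currents. Here the area is controlled by counting the sheets of holomorphic projections.

Minimal graphs of codimension one and complex varieties both minimize area. It is natural to ask whether this property alone implies the extension theorem. The extension problem for general minimal varieties goes back to Harvey--Lawson~\cite{HL75}, who solved it under additional hypotheses. The usual tool in arbitrary codimension is the kernel $-|X|^{2-p}$ (or $\log|X|$ if $p=2$), which is subharmonic on every $p$-dimensional minimal submanifold; see \cite{HL13,HL14}. However, its potentials can be infinite only on sets of dimension at most $p-2$, one dimension short of the two theorems above.

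The purpose of this paper is to close this gap for area-minimizing currents. To state the result, we fix some terminology. Let $M$ be a smooth Riemannian manifold without boundary, not necessarily complete, and let $p\ge2$ be an integer. We use currents in the sense of \cite{Fed69}, with either integer or real coefficients. A \emph{chain} is a compactly supported integral current in the first case and a compactly supported normal current in the second. A \emph{cycle} in an open set $U\subset M$ is a current in $U$ with locally finite mass and zero boundary, which in the first case is also integer rectifiable. We write $\M(T)$ for the mass and $\|T\|$ for the mass measure of $T$.

\begin{definition}\label{def-min}
Let $\Lambda\ge0$. A $p$-cycle $T$ in $U$ is \emph{$\Lambda$-minimizing} in $U$ if
\begin{equation}\label{eq-min}
\|T\|(W)\le\|T+\partial S\|(W)+\Lambda\,\M(S)
\end{equation}
for every open set $W\Subset U$ and every $(p+1)$-chain $S$ supported in $W$.
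\end{definition}

\begin{example}\label{examples}
\begin{enumerate}[(i)]
\item
The case $\Lambda=0$ is that of homologically area-minimizing cycles. It includes absolutely area-minimizing cycles.
\item
Let $\omega$ be a $p$-form of class $C^1$ with comass at most one. We say that $T$ is \emph{calibrated} by $\omega$ if $\omega(\vec T)=1$ holds $\|T\|$-a.e. Since $\partial S(\omega)=S(d\omega)$, such a cycle is $\Lambda$-minimizing in any open set where the comass of $d\omega$ is at most $\Lambda$. Closed forms give the complex, special Lagrangian, associative, coassociative, and Cayley cycles of \cite{HL82}. Forms that are not closed give, for instance, pseudoholomorphic cycles in almost Hermitian manifolds.
\end{enumerate}
\end{example}

Our main theorem reads as follows. Its hypothesis involves only variations supported away from $E$, and it allows the mass near $E$ to be infinite a priori.

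\begin{theorem}\label{thm-main}
Let $E\subset M$ be a closed set with $\Hm^{p-1}(E)=0$, and let $T$ be a $\Lambda$-minimizing $p$-cycle in $M\setminus E$. Then $\|T\|(C\setminus E)<\infty$ for every compact set $C\subset M$, and the extension of $T$ by zero is a $\Lambda$-minimizing cycle in $M$.
\end{theorem}

Applying Theorem~\ref{thm-main} in relatively compact open subsets of $M$, we obtain the Remmert--Stein--Shiffman theorem for all the geometries in Example~\ref{examples}~(ii).

\begin{corollary}\label{cor-cal}
Let $\omega$ be a $p$-form of class $C^1$ on $M$ with comass at most one, and let $E\subset M$ be closed with $\Hm^{p-1}(E)=0$. Then every cycle in $M\setminus E$ calibrated by $\omega$ extends to a cycle in $M$ calibrated by $\omega$.
\end{corollary}

To the best of our knowledge, Corollary~\ref{cor-cal} is new already for smooth special Lagrangian submanifolds of $\mathbb{C}^3$. For integer coefficients and $\Lambda=0$, Theorem~\ref{thm-main} also makes Almgren's regularity theorem~\cite{Alm00} applicable across $E$: the closure of $\spt T$ is a smooth submanifold outside a closed set of dimension at most $p-2$.

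The condition on $E$ cannot be relaxed to $\Hm^{p-1}(E)<\infty$. Indeed, take disjoint closed balls in $\R^p\subset\R^n$ that converge to a point and whose radii satisfy $\sum r_j^{p-1}<\infty$. Give them the same orientation and integer multiplicities larger than $r_j^{-p}$, and let $E$ be the closure of the union of their boundaries. The result is a calibrated cycle in $\R^n\setminus E$ with bounded support and infinite mass.

The proof of Theorem~\ref{thm-main} has three steps. We embed $M$ locally in $\R^n$ and set $k=n-p$. The first step reduces the problem to a scalar equation after all, namely the equation of prescribed $k$-th mean curvature for graphs over $\R^{n-1}$. We establish a form of the De~Giorgi--Stampacchia phenomenon for it: a graph satisfying the natural convexity condition can be pushed down by a fixed amount over an $\Hm^{p-1}$-null set, while it barely moves at a given point outside that set. The reason is that the operator has divergence structure, and that pushing the graph down over a ball of radius $r$ costs a flux of order $r^{n-1-k}=r^{p-1}$.

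In the second step, these graphs serve as barriers. They show that $\Hm^{p-1}$-null sets do not enlarge hulls with respect to a certain cone of functions whose gradient flows decrease $p$-dimensional area. We have no useful bounds for these functions. However, their flows can be composed without any loss, and this produces deformations that fix a neighborhood of $E$, never increase area, and decrease it by a definite factor on a prescribed compact set. Area-nonincreasing retractions are a classical way of proving that a surface is minimizing (see Lawlor~\cite{Law91}). Here they are used to bound the area of a minimizer.

The last step compares $T$ with its deformations. The unknown mass near $E$ cancels, and what remains is the desired bound.

Minimality enters only in the last step. We do not know whether the extension theorem holds for varieties that are merely stationary. For these we prove a weaker statement, Theorem~\ref{thm-stat}, according to which $\Hm^{p-1}$-null sets are removable for the convex hull property.

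The paper is arranged as follows. Section~\ref{sec-prelim} collects background material. The barriers are constructed in Section~\ref{sec-barrier} and the deformations in Section~\ref{sec-deform}. Section~\ref{sec-RST} contains the proof of Theorem~\ref{thm-main}, and Section~\ref{sec-stat} deals with stationary varifolds.

\section{Preliminaries}\label{sec-prelim}

In this section, we recall some facts on currents and on curvature operators, and we introduce the cone of functions used later. Throughout,
\begin{equation*}
n>p\ge2,\qquad m=n-1,\qquad k=n-p,
\end{equation*}
so that $1\le k<m$ and $m-k=p-1$. Points of $\R^n$ are written $X=(x,z)\in\R^m\times\R$. Open balls are denoted by $B_r$ in $\R^n$ and by $D_r$ in $\R^m$.

We use the homotopy formula and slicing by Lipschitz functions \cite[4.1.9, 4.2.1]{Fed69}, the elementary fact that $\Hm^j(K)=0$ implies $\Hm^{j+1}(K\times[0,1])=0$, and the following result.

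\begin{lemma}\label{lem-Federer}\cite[4.1.20, 4.1.21]{Fed69}
A locally flat chain of dimension $j$ whose support is $\Hm^j$-null is zero. The mass measure of a locally normal current of dimension at least $j$ vanishes on $\Hm^j$-null sets.
\end{lemma}

For a symmetric $d\times d$ matrix $G$, let $\sigma_j(G)$ be the $j$-th elementary symmetric function of its eigenvalues, with $\sigma_0=1$, and let $\Gamma_j=\{\sigma_1>0,\dots,\sigma_j>0\}$. The next lemma is standard; see \cite{CNS85,Wan09}.

\begin{lemma}\label{lem-Garding}
Let $1\le j\le d$ and $G\in\Gamma_j$, and let $F$ be the matrix $\partial\sigma_j/\partial G$.
\begin{enumerate}[(i)]
\item
$\Gamma_j$ is an open convex cone that contains the positive definite matrices. The function $\sigma_j^{1/j}$ is concave in $\Gamma_j$ and vanishes on $\partial\Gamma_j$.
\item
If $j\ge2$, the restriction of the quadratic form $G$ to any hyperplane belongs to $\Gamma_{j-1}$.
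\item
$F$ is positive definite, $\tr(FG)=j\sigma_j$, $\tr F=(d-j+1)\sigma_{j-1}$, and $\sigma_j^{(j-1)/j}\le C(d)\sigma_{j-1}$.
\item
If $G$ is diagonal and $G_{ii}\le0$, then $F^{ii}\ge\sigma_{j-1}\ge d^{-1}\tr F$.
\end{enumerate}
\end{lemma}

Let $u$ be a smooth function on a domain in $\R^m$. On its graph, we denote by $\nu$ the upward unit normal, by $\nabla$ the covariant derivative, and by $h=h[u]$ the second fundamental form in an orthonormal frame, so that $\nabla_{ij}X=h_{ij}\nu$. The eigenvalues of $h$ are denoted by $\kappa_i$. We also put
\begin{equation*}
w=\nu\cdot e_n=(1+|Du|^2)^{-1/2},\qquad a=e_n-w\nu .
\end{equation*}
The tangent vector $a$ has vertical component $1-w^2$, and its horizontal component has length at most $w$.

Given $c\ge0$, we say that $u$ is \emph{$(k,c)$-convex} if $h-cI\in\Gamma_k$ everywhere. For such $u$ we set
\begin{equation*}
\mathscr{S}u=\sigma_k(h-cI),\qquad F^{ij}=\frac{\partial\sigma_k}{\partial G_{ij}}(h-cI),\qquad L=F^{ij}\nabla_{ij}.
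\end{equation*}
The Weingarten and Codazzi equations give
\begin{equation}\label{eq-w}
\nabla_iw=-h_{ij}a_j,\qquad Lw=-a\cdot\nabla(\mathscr{S}u)-w\tr(Fh^2).
\end{equation}
Since $h-cI$ is a Codazzi tensor, $F$ is divergence free; see Reilly~\cite{Rei73}. A variation $v$ of $u$ moves the graph with velocity $vw\nu+va$. Hence, by \eqref{eq-w}, the linearization of $\mathscr{S}$ at $u$ is
\begin{equation}\label{eq-lin}
\mathscr{L}v=L(vw)+vw\tr(Fh^2)+v\,a\cdot\nabla(\mathscr{S}u)=\frac1w\nabla_i\big(w^2F^{ij}\nabla_jv\big).
\end{equation}

We now turn to functions on $\R^n$. From now on, $B=B_{1/2}$.

\begin{definition}
A smooth function $\psi$ on a subset of $\R^n$ is \emph{admissible} if
\begin{equation*}
\mathscr{D}\psi\coloneqq D^2\psi-|D\psi|\,I\in\overline{\Gamma}_{k+1}
\end{equation*}
at every point, and \emph{strictly admissible} if $\mathscr{D}\psi\in\Gamma_{k+1}$. We denote by $\mathscr{P}$ the set of admissible functions in $C^\infty(\overline B)$. A compact set $A\subset B$ is \emph{$\mathscr{P}$-convex} if for every $X\in\overline B\setminus A$ there is $\phi\in\mathscr{P}$ with $\phi(X)>\sup_A\phi$.
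\end{definition}

Fix a smooth convex function $\chi$ on $\R$ with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. We have
\begin{equation*}
\mathscr{D}(\psi_1+\psi_2)\ge\mathscr{D}\psi_1+\mathscr{D}\psi_2,\qquad \mathscr{D}(\chi(\psi))\ge\chi'(\psi)\mathscr{D}\psi .
\end{equation*}
Thus $\mathscr{P}$ is a convex cone that is preserved by composition with $\chi$, and a sum of admissible functions is strictly admissible wherever one of its terms is. The function $|X|^2$ is strictly admissible in $\overline B$. By adding a small multiple of it, we may always take $\phi$ strictly admissible in the definition of $\mathscr{P}$-convexity. The empty set and the sets $\{\phi\le t\}\cap\overline{B}_r$, with $\phi\in\mathscr{P}$ and $r<1/2$, are $\mathscr{P}$-convex.

Applying Lemma~\ref{lem-Garding}~(ii) at most $k$ times, we see that an admissible function satisfies
\begin{equation}\label{eq-trace}
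\tr_\Pi D^2\psi\ge(\dim\Pi)\,|D\psi|\quad\text{for every subspace $\Pi$ with }\dim\Pi\ge p,
\end{equation}
with strict inequality if $\psi$ is strictly admissible.

\begin{lemma}\label{lem-ext}
Let $A$ be $\mathscr{P}$-convex.
\begin{enumerate}[(i)]
\item
For every open set $U\supset A$ there is $\psi\in\mathscr{P}$ that vanishes near $A$ and is strictly admissible in $\overline B\setminus U$.
\item
If $\psi_0\in C^\infty(\overline B)$ is admissible near $A$, then some function in $\mathscr{P}$ agrees with $\psi_0$ near $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $X\in\overline B\setminus U$ there is a strictly admissible $\phi\in\mathscr{P}$ that is negative on $A$ and positive at $X$. By compactness, a finite sum of the functions $\chi(\phi)$ proves (i). For (ii), let $\psi_0$ be admissible in $U\supset A$, and take $\psi_0+N\psi$ with $\psi$ as in (i) and $N$ large.
\end{proof}

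\section{Barriers}\label{sec-barrier}

In this section, we construct the barriers by solving a Dirichlet problem for $\mathscr{S}$. The derivative estimates follow the methods of Korevaar~\cite{Kor87} and Caffarelli--Nirenberg--Spruck~\cite{CNS88}; see also Trudinger~\cite{Tru90}. Since those papers treat the case $c=0$, we give the proofs.

\begin{lemma}\label{lem-grad}
Let $0\le c\le1$, let $U\subset\R^m$ be a bounded open set, and let $u\in C^\infty(\overline U)$ be a $(k,c)$-convex solution of $\mathscr{S}u=f(x,u)$. Suppose that, along the graph of $u$,
\begin{equation*}
|u|\le C_0,\qquad f\le C_0,\qquad f_z\ge0,\qquad |D_xf|\le C_0f .
\end{equation*}
Then, for $x_0\in U$, $|Du(x_0)|$ is bounded in terms of $m$, $C_0$, and $\dist(x_0,\partial U)$. Moreover, $\sup_U|Du|$ is bounded in terms of $m$, $C_0$, and $\sup_{\partial U}|Du|$.
\end{lemma}

\begin{proof}
Let $\mathcal{F}=\tr F$. By Lemma~\ref{lem-Garding}~(iii), we have $f\le C\mathcal{F}$ and hence $0<\tr(Fh)=kf+c\mathcal{F}\le C\mathcal{F}$. Since $a\cdot\nabla f\ge-w|D_xf|$, the identity \eqref{eq-w} gives $Lw\le C\mathcal{F}w$.

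Take $\xi\in C^\infty_c(U)$ with $0\le\xi\le1$ and $\xi(x_0)=1$, and consider on the graph the functions
\begin{equation*}
\phi=\xi(x)+\frac{z-C_0}{4C_0},\qquad g=e^{N\phi}-1,
\end{equation*}
where $N\ge1$ will be chosen below. We have $L\phi\ge-C\mathcal{F}$. Also, $\phi\ge1/2$ over $x_0$, and $\phi\le0$ where $\xi=0$. Thus $g/w$ has a positive maximum $\mu$ at an interior point. At that point, $\nabla g=\mu\nabla w$ and $Lg\le\mu Lw\le C\mathcal{F}g$. The latter inequality yields
\begin{equation}\label{eq-grad}
N\,F^{ij}\nabla_i\phi\,\nabla_j\phi\le C\mathcal{F},
\end{equation}
with $C$ independent of $N$.

Choose $w_0>0$ so small that $w\le w_0$ implies
\begin{equation*}
a\cdot\nabla\phi\ge\frac{1-w^2}{4C_0}-w|D\xi|\ge\frac1{8C_0}.
\end{equation*}
Suppose that $w\le w_0$ at the maximum point, and diagonalize $h$ there. For some $i$ we have $a_i\nabla_i\phi\ge(8mC_0)^{-1}$. As $\nabla_i\phi$ is a positive multiple of $\nabla_iw=-\kappa_ia_i$, it follows that $\kappa_i<0$. Hence $F^{ii}\ge\mathcal{F}/m$ by Lemma~\ref{lem-Garding}~(iv). Since $|a_i|\le1$, this contradicts \eqref{eq-grad} once $N$ is large. Therefore $\mu\le e^N/w_0$, which bounds $1/w$ at $x_0$.

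For the second assertion, we take $\xi\equiv1$. Then $1/2\le\phi\le1$, and $g/w$ attains its maximum either on the boundary or at a point where $w\ge w_0$.
\end{proof}

For $R>4$, let
\begin{equation*}
v_R(x)=\sqrt{R^2-16}-\sqrt{R^2-|x|^2},\qquad x\in\overline{D}_4 .
\end{equation*}
Then $h[v_R]=R^{-1}I$, $-16/R\le v_R\le0$, and $v_R=0$ on $\partial D_4$. The following proposition is the main result of this section.

\begin{proposition}\label{prop-barrier}
There is $R_0=R_0(m)$ with the following property. Let $c\ge0$ and $R\ge R_0$, and let $u_0\in C^\infty(\overline{D}_4)$ be a $(k,c)$-convex function such that $u_0-v_R$ is constant outside $D_1$. Let $K\subset D_1$ be a compact set with $\Hm^{m-k}(K)=0$, let $x_0\in D_1\setminus K$, and let $\varepsilon>0$. Then there is a $(k,c)$-convex function $u\in C^\infty(\overline{D}_4)$ such that
\begin{equation*}
u\le u_0\ \text{ in }D_4,\qquad u\le u_0-1\ \text{ on }K,\qquad u(x_0)\ge u_0(x_0)-\varepsilon .
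\end{equation*}
\end{proposition}

\begin{proof}
We take $R_0\ge32$ and note that $c<1/R$. We may assume that $u_0=v_R$ outside $D_1$ and that $\varepsilon<v_R-v_{R/2}$ on $\partial D_{3/2}$.

For a small $\delta>0$, cover $K$ by finitely many balls $D_{r_j}(y_j)$ with $y_j\in K$ and $\sum_jr_j^{m-k}\le\delta$. The radii tend to zero with $\delta$. Adding up cutoff functions supported in the balls $D_{3r_j}(y_j)$, we obtain a nonnegative $\zeta\in C^\infty_c(D_1)$ with
\begin{equation}\label{eq-zeta}
\zeta\ge\binom mk r_j^{-k}\ \text{ in }D_{2r_j}(y_j)\ \text{ for each }j,\qquad\int\zeta\,\mathrm{d}x\le C(m)\delta .
\end{equation}
Fix $\eta\in C^\infty_c(D_{5/2})$ with $0\le\eta\le1$ and $\eta=1$ in $D_2$. Fix also a smooth nondecreasing function $\beta$ with $\beta=0$ on $(-\infty,-3]$ and $\beta=1$ on $[-2,\infty)$. For $t\in[0,1]$, we consider the problem
\begin{equation}\label{eq-Dir}
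\mathscr{S}u=f_t(x,u)\ \text{ in }D_4,\qquad u=0\ \text{ on }\partial D_4,
\end{equation}
where
\begin{equation*}
f_t(x,z)=\mathscr{S}u_0(x)\,e^{\eta(x)(z-u_0(x))}+t\,\zeta(x)\,\beta(z-u_0(x)).
\end{equation*}
The function $u_0$ solves \eqref{eq-Dir} for $t=0$. Since $\partial_zf_t\ge0$, the linearized Dirichlet problem at any $(k,c)$-convex solution is uniquely solvable. The implicit function theorem therefore gives a smooth path of smooth $(k,c)$-convex solutions $u_t$, defined on a maximal interval that contains $0$ and is relatively open in $[0,1]$. We estimate $u=u_t$ uniformly on this interval.

\medskip\noindent
\emph{Step 1: height bounds.} The function $\dot u=\partial_tu_t$ vanishes on $\partial D_4$ and satisfies $\mathscr{L}\dot u-(\partial_zf_t)\dot u=\zeta\beta\ge0$. Hence $\dot u\le0$. We claim that
\begin{equation}\label{eq-C0}
u_0-3\le u\le u_0 .
\end{equation}
Only the lower bound needs a proof. If it fails, then $\mathscr{S}u\le\mathscr{S}u_0$ near each minimum point of $u-u_0$. At such a point the two gradients agree, so all convex combinations of $u$ and $u_0$ are $(k,c)$-convex in a neighborhood. There, $u-u_0$ is a supersolution of a linear elliptic equation with no zeroth order term. By the strong maximum principle the set of minimum points is open. Thus $u-u_0$ is constant, contrary to the boundary condition.

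\medskip\noindent
\emph{Step 2: the flux estimate.} The area element of the graph is $w^{-1}\mathrm{d}x$. Along the boundary of the graph, $\nabla\dot u$ is a nonnegative multiple of the outer conormal. Thus \eqref{eq-lin} and the divergence theorem give
\begin{equation*}
\frac{\mathrm{d}}{\mathrm{d}t}\int_{D_4}\mathscr{S}u_t\,\mathrm{d}x=\int_{D_4}\mathscr{L}\dot u\,\mathrm{d}x\ge0 .
\end{equation*}
Integrating in $t$ and inserting the equation, we find that
\begin{equation*}
\int_{D_4}\big(1-e^{\eta(u-u_0)}\big)\,\mathscr{S}u_0\,\mathrm{d}x\le\int\zeta\,\mathrm{d}x .
\end{equation*}
By \eqref{eq-zeta} and \eqref{eq-C0}, it follows that
\begin{equation}\label{eq-L1}
\int_{D_2}|u-u_0|\,\mathrm{d}x\le C\delta,
\end{equation}
where $C$ does not depend on $\delta$, on the covering, or on $t$.

Fix a neighborhood $U\Subset D_2\setminus K$ of $\{x_0\}\cup\partial D_{3/2}$. For small $\delta$, we have $\zeta=0$ in $U$. Then Lemma~\ref{lem-grad} bounds $Du$ locally in $U$, again independently of $\delta$, the covering, and $t$. In view of \eqref{eq-L1}, we can fix $\delta$ so small that, for all $t$,
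\begin{equation}\label{eq-close}
u\ge u_0-\varepsilon\quad\text{on }\{x_0\}\cup\partial D_{3/2}.
\end{equation}
We also require that $r_j\sup|Du_0|\le1$ for all $j$. From now on, the constants $C$ may depend on $\zeta$, but not on $t$.

\medskip\noindent
\emph{Step 3: gradient bounds.} In $D_4\setminus D_{3/2}$, we have $\mathscr{S}u\le\mathscr{S}v_R<\mathscr{S}v_{R/2}$, so $u-v_{R/2}$ has no interior minimum there. Hence \eqref{eq-close} gives
\begin{equation}\label{eq-caps}
v_{R/2}\le u\le v_R\quad\text{in }\overline{D}_4\setminus D_{3/2}.
\end{equation}
This bounds $Du$ on $\partial D_4$, and Lemma~\ref{lem-grad} then gives $|Du|\le C$ in $D_4$.

Outside $D_{5/2}$, the function $f_t$ is a constant not exceeding $2^m$, and $|u|\le32/R\le1$. By Lemma~\ref{lem-grad}, we have $|Du|\le C_1(m)$ on $\partial D_3$. We choose $R_0\ge64C_1(m)$, so that
\begin{equation}\label{eq-small}
|u|\,|Du|\le1/2\quad\text{on }\partial D_3 .
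\end{equation}

\medskip\noindent
\emph{Step 4: curvature bounds on the boundary.} After a rotation, it suffices to consider the point $4e_1$. In this step, subscripts on $u$ denote partial derivatives, and $2\le i,j\le m$. The equation in $D_4\setminus D_3$ is invariant under rigid motions of the graph. Therefore $\mathscr{L}$ annihilates the functions
\begin{equation*}
x_1u_i-x_iu_1\qquad\text{and}\qquad b=4-x_1-uu_1
\end{equation*}
there. The first of these is bounded and vanishes on $\partial D_4$. The second is nonnegative on $\partial D_4$, vanishes at $4e_1$, and is at least $1/2$ on $\partial D_3$ by \eqref{eq-small}. The maximum principle gives $|x_1u_i-x_iu_1|\le Cb$ in the annulus. Since $\partial_1b=-1-u_1^2$ at $4e_1$, we conclude that $|u_{1i}(4e_1)|\le C$.

At $4e_1$, we use the orthonormal frame $w(e_1+u_1e_n),e_2,\dots,e_m$. The boundary condition gives $h_{ij}-c\delta_{ij}=\mu\delta_{ij}$ with $\mu=wu_1/4-c$. By \eqref{eq-caps}, we have $u_1\ge\partial_1v_R$, and hence $\mu\ge1/R-c>0$. The equation now reads
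\begin{equation*}
\binom{m-1}{k-1}\mu^{k-1}(h_{11}-c)+O(1)=f_t,
\end{equation*}
which bounds $h_{11}$. Thus $|h|\le C$ on $\partial D_4$.

\medskip\noindent
\emph{Step 5: global curvature bounds.} Write the equation as $\sigma_k^{1/k}(h-cI)=g$ with $g=f_t^{1/k}$, and let $\tilde F=k^{-1}g^{1-k}F$ be the derivative of the left-hand side with respect to $h$. Then $\tr(\tilde Fh)=g+c\tr\tilde F\ge g\ge1/C$.

Let $\kappa_1>0$ be the largest principal curvature. Suppose that $\kappa_1/w$ attains its maximum at an interior point, and diagonalize $h$ there. The commutation formula
\begin{equation*}
\nabla_{ii}h_{11}=\nabla_{11}h_{ii}+\kappa_1^2\kappa_i-\kappa_1\kappa_i^2,
\end{equation*}
the concavity of $\sigma_k^{1/k}$, and \eqref{eq-w} give
\begin{align*}
\tilde F^{ij}\nabla_{ij}h_{11}&\ge\nabla_{11}g+\kappa_1^2\tr(\tilde Fh)-\kappa_1\tr(\tilde Fh^2),\\
\tilde F^{ij}\nabla_{ij}w&=-a\cdot\nabla g-w\tr(\tilde Fh^2).
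\end{align*}
Since $g$ is the restriction of a smooth function of $(x,z)$, we have $|\nabla g|\le C$ and $|\nabla_{11}g|\le C(1+\kappa_1)$. Also, $w\ge1/C$ by Step~3. At the maximum point we therefore obtain
\begin{equation*}
0\ge\tilde F^{ij}\nabla_{ij}h_{11}-\frac{\kappa_1}{w}\tilde F^{ij}\nabla_{ij}w\ge\frac{\kappa_1^2}{C}-C(1+\kappa_1).
\end{equation*}
Together with Step~4, this bounds $\kappa_1$ in $\overline{D}_4$. As $\tr h>0$, it bounds $|h|$.

Consequently, $h-cI$ stays in a compact subset of $\Gamma_k$, and the equation is uniformly elliptic and concave in $D^2u$. The Evans--Krylov estimates up to the boundary \cite[Section~17.8]{GT01} and the Schauder estimates bound all derivatives of $u_t$ uniformly in $t$. Hence the path is defined on all of $[0,1]$.

\medskip\noindent
\emph{Step 6: conclusion.} Let $u$ be the solution for $t=1$. By \eqref{eq-C0} and \eqref{eq-close}, it remains to prove that $u\le u_0-1$ on $K$. Suppose that $u(y)>u_0(y)-1$ for some $y\in K\cap D_{r_j}(y_j)$. Lower a closed ball in $\R^n$ of radius $r_j$, with center on the vertical line over $y$, until it first touches the graph, say at $(x,u(x))$. Then $|x-y|\le r_j$ and $u(x)\ge u(y)$, so $u(x)-u_0(x)>-2$. By \eqref{eq-zeta} and \eqref{eq-Dir}, we get $\mathscr{S}u(x)>\binom mkr_j^{-k}$. On the other hand, the ball lies above the graph, so $h\le r_j^{-1}I$ at the contact point. This gives $\mathscr{S}u(x)\le\binom mkr_j^{-k}$, a contradiction.
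\end{proof}

\section{Area-decreasing deformations}\label{sec-deform}

In this section, we first show that adding an $\Hm^{p-1}$-null set preserves $\mathscr{P}$-convexity. We then use this fact to construct the deformations.

We call $X$ a \emph{peak point} of a closed set $Y\subset\R^n$ if $X\in Y$ and there is a strictly admissible function, defined near $X$, whose restriction to $Y$ has a local maximum at $X$. The barriers allow us to move peak points away from a null set.

\begin{lemma}\label{lem-peak}
Let $K\subset\R^n$ be compact with $\Hm^{p-1}(K)=0$, and let $Y\subset\R^n$ be a closed set in which $Y\setminus K$ is dense. Then every peak point of $Y$ is a limit of peak points of $Y$ that do not belong to $K$.
\end{lemma}

\begin{proof}
Let $X_0$ be a peak point and let $\phi$ be a corresponding function. We first reduce to the case $D\phi(X_0)\ne0$. After subtracting a small multiple of $|X-X_0|^2$, the local maximum is strict and $D^2\phi(X_0)$ is invertible. Suppose that $D\phi(X_0)=0$. For small $v\in\R^n$, the strictly admissible function $\phi-v\cdot X$ has a local maximum on $Y$ at a point $X_v$, and $X_v\to X_0$ as $v\to0$. If $D\phi(X_v)=v$ for all small $v$, then the points $X_v$ fill a neighborhood of $X_0$, by the inverse function theorem. In that case $\phi$ has an unconstrained local maximum at $X_0$, although $\Delta\phi>0$. Hence we may replace $X_0$ by an arbitrarily close point $X_v$ and assume that $D\phi(X_0)\neq0$.

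Choose coordinates in which $X_0=0$ and $D\phi(0)$ points in the direction $-e_n$. By Lemma~\ref{lem-Garding}~(ii), there are a quadratic form $Q$ on $\R^m$ with $D^2Q-I\in\Gamma_k$ and a number $\varepsilon_0>0$ such that
\begin{equation}\label{eq-above}
z\ge Q(x)+\varepsilon_0|x|^2\quad\text{for all $(x,z)\in Y$ near }0 .
\end{equation}

Next we join a rescaling of $Q$ to a spherical cap. Let $\widetilde{\max}$ be the convolution of the function $\max$ on $\R^2$ with a radial mollifier of small support. It is smooth and convex, its two partial derivatives are nonnegative and add up to one, and it equals $\max$ where its arguments differ by at least one. Take $N>1$ so large that $q_0(x)=\frac N2(|x|^2-\frac14)$ satisfies $q_0<Q-1$ in $\overline{D}_{1/4}$ and $q_0>Q+1$ in $\overline{D}_4\setminus D_1$. By Lemma~\ref{lem-Garding}~(i),
\begin{equation*}
D^2\,\widetilde{\max}(Q,q_0)-I\in\Gamma_k\quad\text{in }\overline{D}_4 .
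\end{equation*}
For small $r>0$, let $R=1/(Nr)$ and $q_r=(v_R-v_R(e_1/2))/r$. Then $q_r\to q_0$ in $C^2(\overline{D}_4)$ as $r\to0$. Hence, for all small $r$, the function $u_0=r\,\widetilde{\max}(Q,q_r)$ is $(k,r)$-convex, equals $rQ$ in $\overline{D}_{1/4}$, and satisfies the hypotheses of Proposition~\ref{prop-barrier} with $c=r$.

Let $Y_r=Y/r$, $K_r=K/r$, $P=\overline{D}_{1/4}\times[-1,1]$, and $g_0(x,z)=u_0(x)-z$. If $r$ is small, then \eqref{eq-above} shows that $g_0\le0$ on $Y_r\cap P$ and that $g_0<0$ on $Y_r\cap\partial P$. Since $g_0(0)=0$, there is a point $X_1=(x_1,z_1)\in Y_r\setminus K_r$ in the interior of $P$ with
\begin{equation}\label{eq-gap}
g_0(X_1)>\sup_{Y_r\cap\partial P}g_0\qquad\text{and}\qquad g_0(X_1)>\sup_{Y_r\cap P}g_0-1 .
\end{equation}
These inequalities persist if $Y_r$ and $K_r$ are rotated slightly about $X_1$, because $Y_r$ is closed. The directions of the lines through $X_1$ that meet $K_r$ form an $\Hm^{p-1}$-null subset of $\mathbb{S}^{n-1}$. After a small rotation, we may therefore assume that $x_1$ does not belong to the projection $K'$ of $K_r\cap P$ to $\R^m$.

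Let $u$ be given by Proposition~\ref{prop-barrier} for the set $K'$, the point $x_1$, and a small $\varepsilon$. Put $g(x,z)=u(x)-z$. Then $g\le g_0$ in $P$, $g\le g_0-1$ on $K_r\cap P$, and $g(X_1)\ge g_0(X_1)-\varepsilon$. By \eqref{eq-gap}, the maximum of $g$ over $Y_r\cap P$ is attained at an interior point of $P$ that does not belong to $K_r$.

Undoing the rotation and the scaling, we obtain a function $\tilde g$ whose restriction to $Y$ has a local maximum at a point $X_2\notin K$ with $|X_2|\le Cr$. Since $u$ is $(k,r)$-convex, the restriction of $\mathscr{D}\tilde g$ to the hyperplane $(D\tilde g)^\perp$ belongs to $\Gamma_k$. For a symmetric matrix $G$ and a unit vector $e$, we have
\begin{equation*}
\sigma_j(G+s\,e\otimes e)=\sigma_j(G)+s\,\sigma_{j-1}(G|_{e^\perp}).
\end{equation*}
It follows that $e^{s\tilde g}$ is strictly admissible near $X_2$ for large $s$. Thus $X_2$ is a peak point of $Y$.
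\end{proof}

The next theorem has a classical counterpart for polynomial hulls and sets of length zero; see \cite{Sto07}. The first half of its proof is the analogue of Rossi's local maximum principle~\cite{Ros60}.

\begin{theorem}\label{thm-hull}
If $A$ is $\mathscr{P}$-convex and $K\subset B$ is compact with $\Hm^{p-1}(K)=0$, then $A\cup K$ is $\mathscr{P}$-convex.
\end{theorem}

\begin{proof}
Let $Z$ be the set of all $X\in\overline B$ such that $\phi(X)\le\sup_{A\cup K}\phi$ for every $\phi\in\mathscr{P}$. Since $|X|^2\in\mathscr{P}$, the set $Z$ is a compact subset of $B$, and it is $\mathscr{P}$-convex by construction. We must show that $Z=A\cup K$.

We claim that $Z$ has no peak point $X_0$ outside $A\cup K$. Otherwise, after making the local maximum strict and adding a constant, we find a ball $\overline{B}_{2r}(X_0)\subset B\setminus(A\cup K)$ and a strictly admissible function $g$ on it such that $g(X_0)>0$ and $g<0$ on $Z\cap\overline{B}_{2r}(X_0)\setminus B_r(X_0)$. Take $\xi\in C^\infty_c(B_{2r}(X_0))$ with $\xi=1$ in $B_r(X_0)$. Then $\xi\chi(g)$ is admissible near $Z$. By Lemma~\ref{lem-ext}~(ii), it agrees on $Z$ with a function in $\mathscr{P}$. That function vanishes on $A\cup K$ and is positive at $X_0$, contrary to the definition of $Z$.

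Suppose now that there is a point $X_1\in Z\setminus(A\cup K)$. Take a strictly admissible $\phi\in\mathscr{P}$ with $\phi(X_1)>\sup_A\phi$, and let $Y$ be the closure of $Z\setminus K$. A maximum point of $\phi$ on $Y$ is a peak point of $Y$ outside $A$. By Lemma~\ref{lem-peak}, $Y$ also has a peak point outside $A\cup K$. Near that point $Y$ and $Z$ coincide, and this contradicts the claim.
\end{proof}

For the rest of this section, we assume that $M$ is \emph{normalized}. By this we mean that $M\subset\R^n$ is the graph of a smooth map over the open unit ball of a linear subspace, that $0\in M$, and that the differential of the map and the second fundamental form of $M$ have norm at most $1/2$. The symbol $\nabla$ now refers to $M$. The set $M\cap\overline B$ is compact, and $\nabla|X|^2\ne0$ on $M\setminus\{0\}$. We write $M_0=M\cap\overline{B}_{1/4}$.

Since $p\ge2$, it follows from \eqref{eq-trace} that every $\psi\in\mathscr{P}$ satisfies
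\begin{equation}\label{eq-intrinsic}
\tr_\Pi\nabla^2\psi\ge\tfrac12(\dim\Pi)|D\psi|\ge|\nabla\psi|
\end{equation}
for all tangent subspaces $\Pi$ of dimension at least $p$. The first inequality is strict if $\psi$ is strictly admissible.

\begin{definition}
Let $\Xi\subset M$ be closed. Let $\Phi_t$, $0\le t\le\ell$, be an isotopy of $M$ obtained by running, one after another, the flows of finitely many smooth vector fields with compact support in $M\setminus\Xi$. Let $V_t$ be the field in use at time $t$, and set
\begin{equation*}
\alpha_t(X)=\min_{\dim\Pi\ge p}\big(-\dv_\Pi V_t\big)(\Phi_t(X)).
\end{equation*}
We call $\Phi$ a \emph{contraction fixing $\Xi$} if $\alpha_t(X)\ge|\partial_t\Phi_t(X)|$ for all $X\in M_0$ and all $t$. Its \emph{support} is the union of the supports of the fields, and its \emph{factor} is the function
\begin{equation*}
J(X)=\exp\Big(-\int_0^\ell\alpha_t(X)\,\mathrm{d}t\Big),\qquad X\in M_0 .
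\end{equation*}
\end{definition}

Clearly $0<J\le1$, and $J=1$ outside the support. By the first variation formula, the Jacobian of $\Phi_t$ on any tangent subspace of dimension at least $p$ is at most $J_t=\exp(-\int_0^t\alpha)$. Moreover,
\begin{equation*}
\int_0^\ell|\partial_t\Phi_t|\,J_t\,\mathrm{d}t\le\int_0^\ell\alpha_tJ_t\,\mathrm{d}t=1-J .
\end{equation*}
A multivector of mass one is a convex combination of simple unit multivectors. Therefore every chain $R$ of dimension at least $p$ supported in $M_0$ satisfies
\begin{equation}\label{eq-mass}
\M\big((\Phi_\ell)_\#R\big)\le\int J\,\mathrm{d}\|R\|,\qquad\M\big(\Phi_\#([0,\ell]\times R)\big)\le\int(1-J)\,\mathrm{d}\|R\| .
\end{equation}
The chains $R-(\Phi_\ell)_\#R$ and $\Phi_\#([0,\ell]\times R)$ are supported in the support of $\Phi$.

The next proposition says that, along trajectories which avoid a null set, the gain in area produced by a gradient flow can also be achieved while that set is held fixed.

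\begin{proposition}\label{prop-contraction}
Let $E\subset M$ be closed with $\Hm^{p-1}(E)=0$. Let $\phi\in\mathscr{P}$ be strictly admissible, let $A=\{\phi\le0\}\cap M_0$, and let $\gamma_s$ be the flow of $-\nabla\phi$. Fix $\lambda>0$ such that $\tr_\Pi\nabla^2\phi\ge\lambda$ on $M_0$ whenever $\dim\Pi\ge p$. Suppose that $\tau>0$ and that $C$ is a compact set with
\begin{equation*}
\widetilde C\coloneqq\bigcup_{0\le s\le\tau}\gamma_s(C)\subset M_0\setminus(A\cup E).
\end{equation*}
Then there is a contraction fixing $A\cup E$ whose factor satisfies $J\le e^{-\lambda\tau}$ on $C$.
\end{proposition}

\begin{proof}
Let $K=E\cap\overline{B}_{1/3}$ and $A_b=\{\phi\le b\}\cap\overline{B}_{1/4}$. We shall move the points of $C$ down through the level sets of $\phi$ in small stages.

\medskip\noindent
\emph{Step 1: the function for one stage.} Take a smooth function $\xi\colon\R^n\to[0,1]$ with $\xi=0$ near $\widetilde C$ and $\xi=1$ near $A\cup K$. Fix $\delta>0$ so small that $\phi-3\delta\xi\in\mathscr{P}$, and multiply $\chi$ by a constant so that $\chi'(\delta)=1$. For $b\ge0$, the function
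\begin{equation*}
\chi(\phi-3\delta\xi-b+2\delta)
\end{equation*}
belongs to $\mathscr{P}$ and vanishes on $\{\phi<b+\delta/4\}\cap\{\xi\ge3/4\}$. We multiply it by a smooth function that equals one on $\{\xi\le3/4\}$ and zero near $A\cup K$. This does not change it on $\{\phi<b+\delta/4\}$, so the product is admissible near $A_b\cup K$. By Theorem~\ref{thm-hull} and Lemma~\ref{lem-ext}~(ii), the product agrees near $A_b\cup K$ with some $\psi_b\in\mathscr{P}$. In particular,
\begin{equation}\label{eq-psib}
\psi_b=0\ \text{ near }A\cup K,\qquad\psi_b=\chi(\phi-b+2\delta)\ \text{ near }\widetilde C\cap A_b .
\end{equation}

\medskip\noindent
\emph{Step 2: confinement.} We modify $\psi_b$ so that its flow cannot reach $E\setminus K$. Let $\rho\in(1/4,1/3)$. Take a smooth function $\xi_1\colon\R^n\to[0,1]$ with $\xi_1=0$ on $\spt\psi_b$ and $\xi_1=1$ near $K$, and set
\begin{equation*}
g=|X|^2-\rho^2-2\varepsilon\xi_1,\qquad\rho'=\sqrt{\rho^2+\varepsilon}.
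\end{equation*}
For small $\varepsilon>0$, we have $\rho'<1/3$, $g\in\mathscr{P}$, and $\nabla g\cdot\nabla|X|^2>0$ on $M\cap\partial B_{\rho'}$. For $N>0$, the function $\Psi=\psi_b+N\chi(g)$ belongs to $\mathscr{P}$, equals $\psi_b$ in $B_\rho$, and vanishes near $(A\cup E)\cap\overline{B}_{\rho'}$. On $\spt\psi_b\cap\partial B_{\rho'}$ we have $g=\varepsilon$. Hence, if $N$ is large,
\begin{equation*}
\nabla\Psi\cdot\nabla|X|^2\ge0\quad\text{on }M\cap\partial B_{\rho'} .
\end{equation*}
Thus $M\cap\overline{B}_{\rho'}$ is invariant under the forward flow of $-\nabla\Psi$. Using a cutoff function, we obtain a vector field $V$ with compact support in $M\setminus(A\cup E)$ that equals $-\nabla\Psi$ near $M\cap\overline{B}_{\rho'}$.

\medskip\noindent
\emph{Step 3: composition.} Take a positive integer $j$ with $j\delta\ge\max\phi$. For $b=j\delta,(j-1)\delta,\dots,0$ in turn, we run the field $V$ for time $\tau$. The radius $\rho'$ of each stage serves as the radius $\rho$ of the next. Trajectories starting in $M_0$ then always remain where $V=-\nabla\Psi$. By \eqref{eq-intrinsic}, we obtain a contraction $\Phi$ fixing $A\cup E$.

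Let $X\in C$. Suppose that, at the start of the stage with parameter $b$, we have
\begin{equation}\label{eq-induction}
\Phi_t(X)=\gamma_s(X)\in A_b\qquad\text{and}\qquad J_t(X)\le e^{-\lambda s}
\end{equation}
for some $s\in[0,\tau)$. This is true for the first stage, with $s=0$. By \eqref{eq-psib}, the relations \eqref{eq-induction} persist during the stage, with $\mathrm{d}s/\mathrm{d}t=\chi'(\phi-b+2\delta)$, for as long as $s\le\tau$. While $\phi\ge b-\delta$, we have $\mathrm{d}s/\mathrm{d}t\ge1$. So either $s$ reaches $\tau$ during this stage, or \eqref{eq-induction} holds at its end with $b-\delta$ in place of $b$. The second alternative is impossible for $b=0$, because $\phi>0$ on $\widetilde C$. Hence $s$ reaches $\tau$ at some time. Since $J_t$ is nonincreasing in $t$, we conclude that $J(X)\le e^{-\lambda\tau}$.
\end{proof}

The condition that the trajectories avoid $E$ excludes very few points. Indeed, let $Y$ be a compact set whose trajectories stay in $M_0\setminus A$ up to time $\tau$, and put
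\begin{equation}\label{eq-shadow}
E_\tau=\{X\in Y:\gamma_s(X)\in E\text{ for some }s\in[0,\tau]\}.
\end{equation}
This set is compact, contains $E\cap Y$, and is a Lipschitz image of a subset of $E\times[0,\tau]$. Thus $\Hm^p(E_\tau)=0$, and Proposition~\ref{prop-contraction} applies to every compact set $C\subset Y\setminus E_\tau$.

\section{Removable singularity theorem}\label{sec-RST}

In this section, we prove Theorem~\ref{thm-main}. In the next two lemmas, $M$ is normalized and $E\subset M$ is closed with $\Hm^{p-1}(E)=0$. We begin with the finiteness of the mass. For $p\ge3$, the set $E$ may meet every small sphere centered at the origin, so the slices of $T$ by these spheres may have infinite mass as well. This is the reason for the set $A$ in Proposition~\ref{prop-contraction}.

\begin{lemma}\label{lem-finite}
If $T$ is a $\Lambda$-minimizing $p$-cycle in $M\setminus E$ with $\Lambda\le1/2$, then $\|T\|(B_r\setminus E)<\infty$ for some $r>0$.
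\end{lemma}

\begin{proof}
By slicing and Eilenberg's inequality \cite[2.10.25]{Fed69}, we can choose $\rho\in(0,1/8)$ such that $P=\partial(T\res B_\rho)$ is a cycle in $M\setminus E$ and the set $K_0=E\cap\partial B_\rho$ satisfies $\Hm^{p-2}(K_0)=0$. We form cones in $M$ by means of the graph coordinates. Choose a vertex $o\in M\cap B_\rho$ such that the cone $K_1$ over $K_0$ with vertex $o$ does not contain the origin. This excludes only an $\Hm^{p-1}$-null set of vertices. The set $K_1\subset M_0$ is compact, and $\Hm^{p-1}(K_1)=0$. By Theorem~\ref{thm-hull}, it is $\mathscr{P}$-convex, so there is a strictly admissible $\phi\in\mathscr{P}$ with
\begin{equation*}
\phi<0\ \text{ on }K_1,\qquad\phi(0)>0 .
\end{equation*}
Let $A$, $\gamma_s$, and $\lambda$ be as in Proposition~\ref{prop-contraction}.

For a suitable small $\varepsilon>0$, the current $P_1=P\res\{\dist(\cdot,K_0)>\varepsilon\}$ is a chain, and both $P-P_1$ and the cone over $\partial P_1$ with vertex $o$ are supported in $A$. (If $K_0$ is empty, then so is $K_1$, and $P_1=P$.) Let $T_0$ be the cone over $P_1$ with vertex $o$. It is a $p$-chain supported in $M_0$, and
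\begin{equation}\label{eq-T0}
\partial T_0=P\quad\text{in }M\setminus(A\cup E).
\end{equation}
We claim that the factor of every contraction $\Phi$ fixing $A\cup E$ satisfies
\begin{equation}\label{eq-key}
\int_{B_\rho\setminus E}(1-J)\,\mathrm{d}\|T\|\le5\,\M(T_0).
\end{equation}

To see this, choose $\varepsilon'>0$ such that the set $G=\{\dist(\cdot,E)\le\varepsilon'\}$ does not meet the support of $\Phi$ and such that $T_1=T\res(B_\rho\setminus G)$ is a chain. By \eqref{eq-T0}, the boundary of $T_1-T_0$ is supported in $A\cup G$, where $\partial_t\Phi_t=0$. Let $S=\Phi_\#([0,\ell]\times(T_1-T_0))$. This is a chain supported in $M\setminus E$, and the homotopy formula gives
\begin{equation*}
T+\partial S=(T-T_1)+(\Phi_\ell)_\#T_1+T_0-(\Phi_\ell)_\#T_0 .
\end{equation*}
We apply \eqref{eq-min} in an open set $W\Subset M\setminus E$ that contains $\spt T_1$ and the support of $\Phi$. Since $\|T\|(W)=\|T-T_1\|(W)+\M(T_1)<\infty$, we obtain from \eqref{eq-mass} that
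\begin{equation*}
\M(T_1)\le\int J\,\mathrm{d}\|T_1\|+2\,\M(T_0)+\frac12\left(\int(1-J)\,\mathrm{d}\|T_1\|+\M(T_0)\right).
\end{equation*}
As $J=1$ on $G$, this is \eqref{eq-key}.

Since $\phi(0)>0$, there are $r\in(0,\rho)$ and $\tau>0$ such that the trajectories of $\gamma_s$ starting in $Y=M\cap\overline{B}_r$ stay in $M_0\setminus A$ up to time $\tau$. Let $E_\tau$ be given by \eqref{eq-shadow}. For every compact set $C\subset Y\setminus E_\tau$, Proposition~\ref{prop-contraction} and \eqref{eq-key} yield
\begin{equation*}
\|T\|(C)\le\frac{5\,\M(T_0)}{1-e^{-\lambda\tau}} .
\end{equation*}
The right-hand side does not depend on $C$, so it also bounds $\|T\|(Y\setminus E_\tau)$. Finally, $\|T\|(E_\tau\setminus E)=0$ by Lemma~\ref{lem-Federer}.
\end{proof}

The second lemma shows that the variations supported away from $E$ are dense among all variations.

\begin{lemma}\label{lem-dense}
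Let $S$ be a $(p+1)$-chain supported in $M_0$ and let $\varepsilon>0$. Then there is a chain $S'$ supported in $M\setminus E$ such that $\M(S-S')+\M(\partial S-\partial S')\le\varepsilon$.
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop-contraction} with $\phi=1+|X|^2$. Then $A$ is empty and $\gamma_s(M_0)\subset M_0$ for all $s\ge0$. Let $\mu=\|S\|+\|\partial S\|$, choose $\tau$ with $e^{-\lambda\tau}\mu(M_0)\le\varepsilon/2$, and define $E_\tau$ by \eqref{eq-shadow} with $Y=M_0$. By Lemma~\ref{lem-Federer}, we have $\mu(E_\tau)=0$. Hence there is a compact set $C\subset M_0\setminus E_\tau$ with $\mu(M_0\setminus C)\le\varepsilon/2$. The corresponding contraction satisfies $\int J\,\mathrm{d}\mu\le\varepsilon$. By \eqref{eq-mass}, the chain $S'=S-(\Phi_\ell)_\#S$ has the required properties.
\end{proof}

We can now return to a general manifold and finish the proof.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
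We may assume that $\dim M\ge p$. By Nash's theorem~\cite{Nas56}, every point of $M$ has a neighborhood that embeds isometrically in some $\R^n$ with $n>p$. A dilation by a factor $N$ divides both the second fundamental form and the constant $\Lambda$ by $N$. Hence, after a translation and a large dilation, a smaller neighborhood of the point is normalized and $\Lambda\le1/2$. Lemma~\ref{lem-finite} now shows that $\|T\|(C\setminus E)<\infty$ for every compact set $C\subset M$.

Let $\overline T$ be the extension of $T$ by zero. Locally, $\overline T$ is the limit in mass of the locally normal currents $T\res\{\dist(\cdot,E)>\varepsilon_i\}$, for a suitable sequence $\varepsilon_i\to0$. Thus $\overline T$ and $\partial\overline T$ are locally flat. Since $\partial\overline T$ has dimension $p-1$ and is supported in $E$, it vanishes by Lemma~\ref{lem-Federer}. Hence $\overline T$ is a cycle in $M$.

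For a $(p+1)$-chain $S$ in $M$, the quantity
\begin{equation*}
\mathcal{E}(S)=\|\overline T+\partial S\|(W)-\|\overline T\|(W)+\Lambda\,\M(S)
\end{equation*}
is the same for all open sets $W$ with $\spt S\subset W\Subset M$. It is continuous with respect to the norm $\M(S)+\M(\partial S)$, and it is nonnegative if $\spt S\cap E=\emptyset$. By slicing, any $S$ is a finite sum of chains to which Lemma~\ref{lem-dense} applies, each in its own normalized neighborhood. Hence $S$ is a limit, in this norm, of chains supported in $M\setminus E$. Therefore $\mathcal{E}(S)\ge0$, and $\overline T$ is $\Lambda$-minimizing in $M$.
\end{proof}

\section{The convex hull property for stationary varifolds}\label{sec-stat}

In this section, we record what Theorem~\ref{thm-hull} gives without minimality. Recall that a $p$-varifold $\mathbf{V}$ in an open set $U\subset\R^n$ is a Radon measure on the product of $U$ and the Grassmannian of $p$-planes. It is \emph{stationary} if
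\begin{equation}\label{eq-stat}
\int\dv_\Pi V(X)\,\mathrm{d}\mathbf{V}(X,\Pi)=0\quad\text{for all }V\in C^\infty_c(U;\R^n).
\end{equation}
We write $\spt\|\mathbf{V}\|$ for the support in $U$ of its projection to $U$. No rectifiability, density bound, or bound on the total mass is assumed below.

\begin{theorem}\label{thm-stat}
Let $Y,K\subset\R^n$ be compact sets with $\Hm^{p-1}(K)=0$, and let $\mathbf{V}$ be a stationary $p$-varifold in $\R^n\setminus(Y\cup K)$ with bounded support. Then $\spt\|\mathbf{V}\|$ is contained in the convex hull of $Y$.
\end{theorem}

In particular, if a bounded nonempty $p$-dimensional minimal submanifold without boundary is properly immersed in the complement of a compact set $K$, then $\Hm^{p-1}(K)>0$. This holds whatever its area and topology may be.

\begin{proof}[Proof of Theorem~\ref{thm-stat}]
Let $A$ be a closed ball containing $Y$. After a translation and a dilation, $A$ is centered at the origin, and $A$, $K$, and $\spt\|\mathbf{V}\|$ all lie in $B_{1/4}$. By Theorem~\ref{thm-hull}, the set $A\cup K$ is $\mathscr{P}$-convex. Given an open set $U\supset A\cup K$, let $\psi$ be as in Lemma~\ref{lem-ext}~(i). Since $\psi$ vanishes near $Y\cup K$, we may use $D\psi$, cut off outside $B_{1/3}$, in \eqref{eq-stat}. By \eqref{eq-trace}, the integrand is nonnegative, and it is positive outside $U$. Hence $\mathbf{V}$ has no mass outside $U$. As $U$ is arbitrary and $\spt\|\mathbf{V}\|$ does not meet $K$, we obtain $\spt\|\mathbf{V}\|\subset A$. The intersection of all such balls $A$ is the convex hull of $Y$.
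\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm00}
F.~J. Almgren, Jr.
\newblock {\em Almgren's big regularity paper}.
\newblock World Scientific, River Edge, NJ, 2000.

\bibitem{Ber51}
L.~Bers.
\newblock Isolated singularities of minimal surfaces.
\newblock {\em Ann. of Math. (2)}, 53:364--386, 1951.

\bibitem{CNS85}
L.~Caffarelli, L.~Nirenberg, and J.~Spruck.
\newblock The {D}irichlet problem for nonlinear second order elliptic equations. {III}. {F}unctions of the eigenvalues of the {H}essian.
\newblock {\em Acta Math.}, 155:261--301, 1985.

\bibitem{CNS88}
L.~Caffarelli, L.~Nirenberg, and J.~Spruck.
\newblock Nonlinear second-order elliptic equations. {V}. {T}he {D}irichlet problem for {W}eingarten hypersurfaces.
\newblock {\em Comm. Pure Appl. Math.}, 41:47--70, 1988.

\bibitem{DGS65}
E.~De~Giorgi and G.~Stampacchia.
\newblock Sulle singolarit\`a eliminabili delle ipersuperficie minimali.
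\newblock {\em Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Nat. (8)}, 38:352--357, 1965.

\bibitem{Fed69}
H.~Federer.
\newblock {\em Geometric measure theory}.
\newblock Springer, New York, 1969.

\bibitem{GT01}
D.~Gilbarg and N.~S. Trudinger.
\newblock {\em Elliptic partial differential equations of second order}.
\newblock Classics in Mathematics. Springer, Berlin, 2001.

\bibitem{Har74}
R.~Harvey.
\newblock Removable singularities for positive currents.
\newblock {\em Amer. J. Math.}, 96:67--78, 1974.

\bibitem{HL75}
R.~Harvey and H.~B. Lawson, Jr.
\newblock Extending minimal varieties.
\newblock {\em Invent. Math.}, 28:209--226, 1975.

\bibitem{HL82}
R.~Harvey and H.~B. Lawson, Jr.
\newblock Calibrated geometries.
\newblock {\em Acta Math.}, 148:47--157, 1982.

\bibitem{HL13}
F.~R. Harvey and H.~B. Lawson, Jr.
\newblock $p$-convexity, $p$-plurisubharmonicity and the {L}evi problem.
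\newblock {\em Indiana Univ. Math. J.}, 62:149--169, 2013.

\bibitem{HL14}
F.~R. Harvey and H.~B. Lawson, Jr.
\newblock Removable singularities for nonlinear subequations.
\newblock {\em Indiana Univ. Math. J.}, 63:1525--1552, 2014.

\bibitem{Kim25}
M.~Kim.
\newblock Removable singularities for nonlocal minimal graphs.
\newblock {\em arXiv preprint}, 2025.

\bibitem{Kor87}
N.~J. Korevaar.
\newblock A priori interior gradient bounds for solutions to elliptic {W}eingarten equations.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 4:405--421, 1987.

\bibitem{Law91}
G.~R. Lawlor.
\newblock A sufficient criterion for a cone to be area-minimizing.
\newblock {\em Mem. Amer. Math. Soc.}, 91(446), 1991.

\bibitem{Mir77}
M.~Miranda.
\newblock Sulle singolarit\`a eliminabili delle soluzioni dell'equazione delle superficie minime.
\newblock {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 4:129--132, 1977.

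\bibitem{Nas56}
J.~Nash.
\newblock The imbedding problem for {R}iemannian manifolds.
\newblock {\em Ann. of Math. (2)}, 63:20--63, 1956.

\bibitem{Nit65}
J.~C.~C. Nitsche.
\newblock {\"U}ber ein verallgemeinertes {D}irichletsches {P}roblem f\"ur die {M}inimalfl\"achengleichung und hebbare {U}nstetigkeiten ihrer {L}\"osungen.
\newblock {\em Math. Ann.}, 158:203--214, 1965.

\bibitem{Rei73}
R.~C. Reilly.
\newblock Variational properties of functions of the mean curvatures for hypersurfaces in space forms.
\newblock {\em J. Differential Geometry}, 8:465--477, 1973.

\bibitem{RS53}
R.~Remmert and K.~Stein.
\newblock {\"U}ber die wesentlichen {S}ingularit\"aten analytischer {M}engen.
\newblock {\em Math. Ann.}, 126:263--306, 1953.

\bibitem{Ros60}
H.~Rossi.
\newblock The local maximum modulus principle.
\newblock {\em Ann. of Math. (2)}, 72:1--11, 1960.

\bibitem{Shi68}
B.~Shiffman.
\newblock On the removal of singularities of analytic sets.
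\newblock {\em Michigan Math. J.}, 15:111--120, 1968.

\bibitem{Sim77}
L.~Simon.
\newblock On a theorem of de {G}iorgi and {S}tampacchia.
\newblock {\em Math. Z.}, 155:199--204, 1977.

\bibitem{Sto07}
E.~L. Stout.
\newblock {\em Polynomial convexity}.
\newblock Birkh\"auser, Boston, MA, 2007.

\bibitem{Tru90}
N.~S. Trudinger.
\newblock The {D}irichlet problem for the prescribed curvature equations.
\newblock {\em Arch. Rational Mech. Anal.}, 111:153--179, 1990.

\bibitem{Wan09}
X.-J. Wang.
\newblock The $k$-{H}essian equation.
\newblock In {\em Geometric analysis and PDEs}, volume 1977 of {\em Lecture Notes in Math.}, pages 177--252. Springer, 2009.

\end{thebibliography}
\end{document}
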